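\documentclass[11pt]{article}
\usepackage{amssymb,amsfonts,amsmath}
\makeatletter \@addtoreset{equation}{section} \makeatother
\renewcommand{\theequation}{\thesection.\arabic{equation}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\E}{\mathbf{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Er}{\mathcal{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Tr}{\mathrm{Tr\,}}

\begin{document}

\title{Polylogarithmic relative entropy between the spectra of the Wigner and Gaussian random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compare the joint law of all $n$ eigenvalues of a real Wigner matrix with that of the Gaussian Orthogonal
Ensemble (GOE). We assume no smoothness of the entries and no matching of moments beyond the second, so random sign
matrices are included. We prove that, after a Gaussian component of arbitrarily small variance $t$ is added, the
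relative entropy of the two laws is at most $C\log^C(n/t)$. For integer entries this is optimal up to the value of
the exponent. As a result, exponential moment bounds for the GOE give bounds for Wigner matrices, for arbitrary
statistics of the spectrum, linear or not, down to stretched exponentially small scales. In particular, the two
spectra can be coupled so that all but $\sqrt n\log^Cn$ eigenvalues agree to superpolynomial accuracy.
\end{abstract}

\section{Introduction}

A real Wigner matrix is a symmetric $n\times n$ matrix
\begin{equation}\label{MW}
M=n^{-1/2}W,\qquad W=\{w_{jk}\}_{j,k=1}^n,
\end{equation}
whose entries $w_{jk}$, $j\le k$, are independent. We assume that the off-diagonal entries have a common law, that
the diagonal entries have a common law, and that for some $\alpha>0$
\begin{equation}\label{cond}
\E w_{jk}=0,\qquad \E w_{jk}^2=1\ \ (j\ne k),\qquad \mathbf{P}\{|w_{jk}|>u\}\le\alpha^{-1}e^{-u^\alpha}.
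\end{equation}
Constants $c,C>0$ depend only on $\alpha$. We denote by $G$ the GOE matrix, for which the entries are Gaussian and
the diagonal variance is $2$. We write $\E_G$ for the expectation in the case $W=G$, and $\lambda(\cdot)$ for the
ordered vector of eigenvalues.

A basic question is how much the fluctuations of the spectrum remember about the law of the entries. For the linear
statistics $\mathcal{N}_n[\varphi]=\sum_j\varphi(\lambda_j(M))$ with smooth $\varphi$ they remember very little. The
central limit theorem holds, and its variance involves only the fourth moment and the variance of the diagonal
\cite{LP}. Shcherbina \cite{Sh} proved this for $\varphi$ in the Sobolev space $\mathcal{H}_s$, $s>3/2$, by means of
an inequality which turns a variance bound for the resolvent into one for a whole class of test functions. The
exponent was lowered to $s>1$ by Sosoe and Wong \cite{SW}, and to $s>1/2$, in the bulk and for entries with smooth
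densities, by Landon and Sosoe \cite{LS}. The functions $\varphi(\lambda)=e^{iT\lambda}$, which give the spectral
form factor, were treated in \cite{CES} for $T$ up to a power of $n$ less than one.

Rougher test functions see finer scales. On the scale $n^{-1}$ the statistics of finitely many eigenvalues are
universal \cite{ESY,TV,EY}. Some smaller scales were reached for smooth entries in \cite{Bo}, and scales down to
$n^{-3/2+\varepsilon}$ for entries with sufficiently many atoms in \cite{Zh}. The relative entropy of the whole
spectrum is a standard tool in the dynamical proofs of universality \cite{ERSY,ESY}. There it is bounded by powers
of $n$, for matrices with a Gaussian component of variance at least $n^{-1}$.

In this paper we treat all statistics and all scales at once. A discrete law is singular with respect to the GOE,
so a resolution has to be fixed. We do this by setting
\[
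W_t=\sqrt{1-t}\,W+\sqrt t\,G,\qquad 0<t\le1,
\]
with $G$ independent of $W$. This moves the eigenvalues of $M$ by $O(\sqrt t)$. Let $D(\cdot\|\cdot)$ denote the
relative entropy of two laws.

\begin{theorem}\label{t:1}
Under conditions (\ref{cond}), for all $n\ge3$ and $0<t\le1$,
\begin{equation}\label{main}
D\big(\lambda(W_t)\,\|\,\lambda(G)\big)\le C\log^C(n/t).
\end{equation}
More generally, suppose that we observe the eigenvalues together with $k$ fixed rows of the matrix of eigenvectors,
each eigenvector having an independent random sign. Then the relative entropy is at most
$C\big((k+1)\log(n/t)\big)^C$.
\end{theorem}

For comparison, the relative entropy of the matrices themselves is of order $n^2\log(1/t)$ for sign entries and
small $t$. The right-hand side of (\ref{main}) cannot be replaced by a constant, or even by $C\log(n/t)$.

\begin{proposition}\label{p:low}
If the entries of $W$ are integers, $n\ge C$ and $e^{-n}\le t\le n^{-C}$, then
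\[
D\big(\lambda(W_t)\,\|\,\lambda(G)\big)\ge c\log^2(1/t)/\log n.
\]
\end{proposition}

Since $t$ enters (\ref{main}) only through its logarithm, the Gaussian component can be removed. This gives a
transfer inequality which applies to every Lipschitz statistic of the spectrum.

\begin{theorem}\label{t:2}
Let $F:\R^n\to\R$ have Lipschitz constant $\mathrm{Lip}\,F$ in the maximum norm. Under conditions (\ref{cond}),
\[
\E F(\lambda(M))\le\log\E_G\,e^{F(\lambda(M))}+C\log^C(n+\mathrm{Lip}\,F).
\]
\end{theorem}

Here are three applications. They remain informative when $\mathrm{Lip}\,\varphi$ and $1/\varepsilon$ are as large
as $e^{n^c}$.

\begin{theorem}\label{t:3}
Assume (\ref{cond}) and let $0<\varepsilon<1$.

(a) For every test function with $|\varphi|\le1$,
\[
\E\big|\mathcal{N}_n[\varphi]-\E_G\mathcal{N}_n[\varphi]\big|^2\le Cn\log^C(n+\mathrm{Lip}\,\varphi).
\]

(b) The spectra of $M$ and $n^{-1/2}G$ can be coupled, and their points matched in pairs, so that the expected
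number of pairs at distance greater than $\varepsilon$ is at most $C\sqrt n\log^C(n/\varepsilon)$.

(c) Choose $m$ eigenvalues uniformly, without replacement, from each of the two spectra. The two samples can be
coupled so that all their points agree within $\varepsilon$ with probability at least
$1-C\sqrt{m/n}\log^C(n/\varepsilon)$.
\end{theorem}

The order $n$ in (a) is that of the plateau of the spectral form factor. Because of the logarithmic factors, our
results give the size of the fluctuations of rough linear statistics but not their limit laws. We have not tried to
optimize the exponent $C$ or the tail condition in (\ref{cond}).

The proof of Theorem \ref{t:1} starts from the fact that the same data can be read in two ways. The spectrum of $W$
together with the last row of its eigenvector matrix is equivalent to the corner entry, the spectrum of the minor,
and the last column $x$ of $W$ written in the eigenbasis of the minor. So, on average over the size of the matrix,
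a coordinate vector $e_a$ and a vector $x$ with independent entries are almost equally far from Gaussian when they
are seen from the eigenbasis. But $x=\sum x_ae_a$ is a long sum, and we show that it is closer to Gaussian than its
summands by a definite factor (Proposition \ref{p:main}). Hence both are nearly Gaussian. Two estimates along
Ornstein--Uhlenbeck flows (Lemmas \ref{l:short} and \ref{l:long}) then pass from the eigenvectors to the eigenvalues.

The comparison of a sum with its summands rests on the Fisher information proof of the Shannon--Stam inequality
\cite{St,Bl}. Our summands are dependent, and we deal with this by revealing additional random vectors, in the
spirit of the pinning lemma of \cite{Mo}. A row by row chain rule combined with an entropic central limit theorem
was used for Wishart matrices in \cite{BG}. The expansion (\ref{stein}) is of the kind used in \cite{LP}, and Lemma
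\ref{l:nf} is a version of the Schrieffer--Wolff transformation of perturbation theory.

\section{Proofs}

Until the end of the proof of Theorem \ref{t:1} we write $W$ for $W_t$, and $\nu$ for the law of its off-diagonal
entries. Conditions (\ref{cond}) hold for it uniformly in $t$. Put
\[
L=\log(n/t),\qquad \tau_0=(t/n)^{10},\qquad \ell=\log^Cn .
\]
We write $A\lesssim B$ if $A\le L^CB$, and we denote by $\Er$ any quantity bounded by $((k+1)L)^C$. Since
$D(W\|G)\le Cn^2L$, we may assume that $n$ is large and that $(k+1)L\le n^c$ with $c$ as small as we wish. An event
or a number is \emph{negligible} if its probability or size is $O(n^{-p})$ for every $p$. The exponent in $\ell$ is
such that $\{|w_{jk}|>\ell\}$ is negligible. The auxiliary statements are written for the size $n$, but they hold,
with the same parameters, for all sizes between $n/3$ and $2n$.

For symmetric matrices we use the inner product $\langle A,B\rangle=\frac12\Tr AB$ and its norm $\|\cdot\|$, so that
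$G$ is a standard Gaussian vector. Tensors carry the Hilbert--Schmidt norm. We use freely de Bruijn's identity, the
Gaussian Poincar\'e and logarithmic Sobolev inequalities, and Talagrand's inequality on the unit sphere of $\R^d$
(see \cite{BGL}). The last one says that a law of relative entropy $D$ can be coupled to the uniform law with mean
square distance at most $2D/(d-2)$.

Let $O$ be a Haar distributed orthogonal matrix independent of $W$. For a subspace $P\subset\R^n$, with orthogonal
projection $\Pi_P$, put
\[
X=OWO^T,\qquad\omega_P=(X,O|_P),\qquad \D(P)=\E\log p_P(W).
\]
Here $p_P$ is the density of $W$ with respect to $G$, averaged over the orthogonal conjugations which fix $P$
pointwise. Thus $\D(P)$ is the relative entropy of $\omega_P$ with respect to its GOE version. It increases with $P$
and lies between $0$ and $Cn^2L$. The quantities in Theorem \ref{t:1} are $\D(0)$ and
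$\D(\mathrm{span}\{e_1,\dots,e_k\})$. We write $P+v$ for $P+\R v$ and set
\[
\delta(v|P)=\D(P+v)-\D(P).
\]
For the GOE the matrices $X$ and $O$ are independent. Hence $\delta(v|P)$ is the conditional relative entropy, given
$\omega_P$, of $O(v-\Pi_Pv)$ with respect to the uniform law on its sphere in $(OP)^\perp$. Random subspaces will
always be independent of $(W,O)$, and these quantities are computed with the subspace held fixed.

Below $g$ denotes an independent standard Gaussian vector. For a random vector $Y$ and a random element $\omega$, let
$I_\tau$ be the conditional Fisher information, given $\omega$, of $Y+\sqrt\tau g$ relative to $N(0,(1+\tau)I)$. Let
$h(Y|\omega)$ be the corresponding conditional relative entropy for $\tau=\tau_0$. The usual formula for the score
and de Bruijn's identity give
\begin{align}
d_\tau(Y|\omega)&:=\E\big|\E\{\sqrt\tau\,Y-g\,|\,\omega,\,Y+\sqrt\tau g\}\big|^2=\tau(1+\tau)^2I_\tau,\label{d}\\
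h(Y|\omega)&=\int d_\tau(Y|\omega)\,\mu(d\tau),\qquad
\mu(d\tau)=\frac{\mathbf{1}_{\tau\ge\tau_0}\,d\tau}{2\tau(1+\tau)^2}.\label{h}
\end{align}
We also note that the Lebesgue density $\rho$ of $Y+\sqrt\tau g$ satisfies
\begin{equation}\label{grad}
|\nabla\log\rho(y)|\le\tau^{-1}\E|y-Y|,
\end{equation}
because conditioning on $Y+\sqrt\tau g=y$ reweights the law of $Y$ by a decreasing function of $|y-Y|$.

\begin{lemma}\label{l:hd}
Let $\dim P\le\sqrt n$.

(a) If $v^\perp=v-\Pi_Pv$ satisfies $|v^\perp|\ge\sqrt n/2$, then
\[
h(Ov|\omega_P)\le\delta(v|P)+C\big((1+\dim P)L+|\Pi_Pv|^2+(|v^\perp|-\sqrt n)^2\big).
\]

(b) If $v_1,\dots,v_j$ is an orthonormal basis of $Q$, $j\le\sqrt n$ and $\|\Pi_P\Pi_Q\|_{op}\le1/2$, then
\[
\D(P+Q)-\D(P)\le h(\sqrt nOv_1,\dots,\sqrt nOv_j|\omega_P)+1 .
\]
\end{lemma}

\textit{Proof.} (a) Fix $\omega_P$. Let $\mathsf q$ be the law which $Ov+\sqrt{\tau_0}g$ would have if $Ov^\perp$
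were uniform on its sphere, and let $\mathsf n=N(0,(1+\tau_0)I)$. The function $\log(d\mathsf q/d\mathsf n)$ is
invariant under the rotations fixing $OP$, so it has the same mean under the true law as under $\mathsf q$. By data
processing, $h(Ov|\omega_P)\le\delta(v|P)+D(\mathsf q\|\mathsf n)$.

Condition a standard Gaussian vector on the following event: its projection on $OP$ is within $\sqrt{\tau_0}$ of
$O\Pi_Pv$, and the length of the remaining component is within $\sqrt{\tau_0}$ of $|v^\perp|$. If $p$ is the
probability of this event, then $\log(1/p)$ is bounded by the error term in (a). Add $\sqrt{\tau_0}g$ to the
conditioned vector and call the resulting law $\mathsf q'$. Then $\mathsf n\ge p\mathsf q'$. Moreover
$D(\mathsf q\|\mathsf q')\le2$, since before the noise is added the two vectors can be coupled within
$2\sqrt{\tau_0}$. Thus $D(\mathsf q\|\mathsf n)\le2+\log(1/p)$.

(b) Let $Y_i=\sqrt nOv_i+\sqrt{\tau_0}g_i$. Define an isometry $\hat O$ of $P+Q$ as $O$ on $P$, and on the orthogonal
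complement of $P$ in $P+Q$ as the isometric part of the linear map
$v_i-\Pi_Pv_i\mapsto n^{-1/2}\Pi_{(OP)^\perp}Y_i$. If the $Y_i$ were independent isotropic Gaussian vectors, $\hat O$
would be a uniform extension of $O|_P$. The conditional density of $O|_{P+Q}$ with respect to this uniform law is
$p_{P+Q}/p_P$. Hence data processing and the variational formula for the entropy bound $h$ from below by
\[
\E\log p_{P+Q}(\hat O^TX\hat O)-\D(P),
\]
where $\hat O$ is extended to an orthogonal matrix. By the angle condition the extension can be chosen with
$\E\|\hat O-O\|_{op}^2\le C\tau_0$. By (\ref{grad}), $\|\nabla\log p_{P+Q}(A)\|\le Ct^{-1}(n+\|A\|)$. So replacing
$\hat O$ by $O$ costs at most $Ct^{-1}n^2\sqrt{\tau_0}\le1$. $\square$

\begin{lemma}\label{l:mom}
Let $\dim P\le\sqrt n$, and let $a$ be an independent index, uniform on a set of at least $n/2$ indices. Put
$y=Oe_a$ and $\Delta(P)=1+\dim P+\E_a\delta(e_a|P)$. There is a uniform unit vector $\bar y$, independent of
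$\omega_P$, with $\E|y-\bar y|^2\le C\Delta(P)/n$. Moreover,
\[
\E\big\|\E\{y^{\otimes r}|\omega_P\}\big\|^2\le C\Delta(P)/n^2,\qquad r=3,4 .
\]
\end{lemma}

\textit{Proof.} Replace $e_a$ by the nearest unit vector of $P^\perp$, apply Talagrand's inequality in $(OP)^\perp$,
and couple the uniform laws on this sphere and on the whole sphere. The first and the last steps cost $C\dim P/n$ in
mean square. This gives $\bar y$.

Given $\omega_P$, the second moment matrices of $y$ and $\bar y$ are at most $2I/n$. So for a symmetric tensor $T$
of norm one the conditional means of $\|T[y,\cdot]\|^2$ and $\|T[\bar y,\cdot]\|^2$ are at most $2/n$. Changing one
argument at a time, we obtain
\[
\big\|\E\{y^{\otimes r}-\bar y^{\otimes r}|\omega_P\}\big\|^2\le Cn^{-1}\E\{|y-\bar y|^2|\omega_P\}.
\]
Finally, $\E\bar y^{\otimes3}=0$ and $\|\E\bar y^{\otimes4}\|^2\le3/n^2$. $\square$

\begin{lemma}\label{l:herm}
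Let $f$ have polynomial growth, $F(z)=\E f(z+\sqrt\tau g)$ and $\sigma^2(z)=\mathbf{Var}\,f(z+\sqrt\tau g)$. Then
$\|\nabla^jF(z)\|\le\sqrt{j!}\,\tau^{-j/2}\sigma(z)$ for $j\ge1$. If $\Gamma,v_1,\dots,v_j$ are bounded random
vectors, $|\Gamma|\le\sqrt\tau$, and $(\tilde v_i)$ is an independent copy of $(v_i)$, then
\[
\E\big|\nabla^jF(z+\Gamma)[v_1,\dots,v_j]\big|\le C_j\,\sigma(z)\,\tau^{-j/2}
\Big(\E\prod_{i}|\langle v_i,\tilde v_i\rangle|\Big)^{1/2}.
\]
\end{lemma}

\textit{Proof.} The Hermite expansion gives $\sigma^2=\sum_{j\ge1}\tau^j\|\nabla^jF\|^2/j!$. For the second claim,
let $\epsilon$ be the sign of the expression under the modulus, and expand $\nabla^jF$ in its Taylor series at $z$.
It remains to use $\sum_r\sqrt{(j+r)!}/r!<\infty$ and
\[
\|\E\,\epsilon\,v_1\otimes\dots\otimes v_j\otimes\Gamma^{\otimes r}\|^2\le
\tau^r\,\E\prod_i|\langle v_i,\tilde v_i\rangle|.\quad\square
\]

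Lemma \ref{l:herm} will be combined with the following expansion. Let $\xi$ have law $\nu$, and let $\phi$ be a
smooth random function independent of $\xi$. Then, up to a negligible error,
\begin{equation}\label{stein}
\E\{\xi\phi'(\xi)-\phi''(\xi)\}=\tfrac12\E\xi^3\;\E\phi'''(\xi)
+O\Big(\ell^4\,\E\sup_{|u|\le2\ell}|\phi^{(4)}(\xi+u)|\Big).
\end{equation}
Indeed, the formula is exact for cubic polynomials, and we subtract from $\phi$ its Taylor polynomial at $0$. In both
of our applications $\phi$ is a restriction of $F$ to a line, $\tau\ge1/n$, and $|\nabla f(z)|\le n^C(1+|z|)$ by
(\ref{grad}). The first four derivatives of $F$ then obey a bound of the same form, so negligible events may be
discarded.

\medskip

We now compare a sum of coordinate vectors with its summands. Fix $P$, and let $Z$ be an $n\times n$ matrix of
independent standard Gaussian variables. For a subspace $Q$ and any $v\in\R^n$ put
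\[
q_Q(v)=\int\E\Big|\E\big\{(\sqrt{\tau n}\,O-Z)v\,\big|\,\omega_P,\,(\sqrt n\,O+\sqrt\tau Z)|_Q\big\}\Big|^2\mu(d\tau).
\]
This is a nonnegative quadratic form in $v$. It increases with $Q$, and $q_Q(v)\le CnL|v|^2$. By (\ref{h}), its trace
over $Q$ is the entropy $h$ of Lemma \ref{l:hd}(b).

A \emph{sample on} $B\subset\{1,\dots,n\}$ is a vector with independent entries of law $\nu$ on $B$ and zeros
elsewhere. Let $N\ge2$ be an integer, to be chosen later, and let $r=\lceil\log_2n\rceil$. Give each $b\in B$ an
independent level, equal to $i\in\{1,\dots,r\}$ with probability $2^{-i}$ and to $\infty$ with probability $2^{-r}$.
Let $\mathcal R_B$ be the span of $N$ independent samples on each finite level and of the vectors $e_b$ of level
$\infty$.

\begin{lemma}\label{l:q}
(a) If $P\subset P'$, $Q\subset P'+e_a$ and $\dim P'\le\sqrt n$, then
\[
q_Q(e_a)\le(1+N^{-1})\delta(e_a|P')+CNL\big(1+\dim P'+n|\Pi_{P'}e_a|^2\big).
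\]

(b) If $Q$ is fixed and $v$ is a sample on $B$, then
\[
\E q_{Q+v}(v)\le\frac N{N-1}\sum_{a\in B}\E q_{Q+\mathcal R_B+e_a}(e_a).
\]
\end{lemma}

\textit{Proof.} (a) Let $e^\perp=e_a-\Pi_{P'}e_a$. The variables on which we condition in $q_Q$ are functions of
$\omega_{P'}$, $Z|_{P'}$ and $(\sqrt nO+\sqrt\tau Z)e^\perp$. Since $Z|_{P'}$ is independent of $(W,O,Ze^\perp)$, we
get $q_Q(e^\perp)\le h(\sqrt nOe^\perp/|e^\perp|\;|\,\omega_{P'})$ if $e^\perp\ne0$. Now use Lemma \ref{l:hd}(a) and
\[
q_Q(e_a)\le(1+N^{-1})q_Q(e^\perp)+(1+N)q_Q(\Pi_{P'}e_a).
\]

(b) Let $v^1=v$, let $v^2,\dots,v^N$ be independent samples on $B$, and put $u=v^1-\frac1{N-1}\sum_{i\ge2}v^i$. Give
each $b\in B$ an independent uniform binary word of length $r$. For a word $w$, let $B_w$ be the set of indices whose
words begin with $w$, and let $u_w$ be the restriction of $u$ to $B_w$. Let $Q_w$ be spanned by $Q$ and by the
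restrictions of $v^1,\dots,v^N$ to $B_w$ and to each of the sets $B_{w_1\dots w_{i-1}\bar w_i}$, where
$\bar w_i=1-w_i$.

Since $\E\{u|v\}=v$, we have $\E q_{Q+v}(v)\le\E q_{Q_\emptyset}(u)$. Next, $Q_w\subset Q_{w0}=Q_{w1}$. A permutation
of $v^1,\dots,v^N$ on $B_{w1}$ alone preserves their joint law, the space $Q_{w0}$ and the vector $u_{w0}$. The
average of $u_{w1}$ over these permutations is zero. So the cross term has mean zero, and
\[
\E q_{Q_w}(u_w)\le\E q_{Q_{w0}}(u_{w0})+\E q_{Q_{w1}}(u_{w1}).
\]
Iterate down to the words of length $r$, and then enlarge $Q_w$ by the vectors $e_b$, $b\in B_w$. Given the words,
the enlarged space is independent of $u_w$, whose entries are independent and centered, with variance $N/(N-1)$.
Finally, if $w$ is the word of $a$, the enlarged space has the law of $Q+\mathcal R_B+e_a$: the level of $b\ne a$ is
the first place where its word differs from $w$. $\square$

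\medskip

Lemma \ref{l:q} enlarges the subspace on which we condition. We therefore introduce a class of random subspaces which
is stable under this operation. Let $K\le\Er$ be an integer, to be chosen later, and let $\Theta=K^2\ell^C$. A
\emph{pattern} $\pi$ is a list of $|\pi|\le K$ Borel subsets of $[0,1]$, each declared \emph{ordinary} or
\emph{thin}. Thin sets must have measure at most $\Theta/n$. Give the indices $a$ independent uniform types
$\vartheta_a\in[0,1]$. An ordinary set $A$ contributes an independent sample on $\{a:\vartheta_a\in A\}$. A thin set
$A$ contributes all the vectors $e_a$ with $\vartheta_a\in A$. Let $P^\pi$ be the span of all these vectors. Outside
a negligible event $\dim P^\pi\le3K\Theta\le\Er$.

To \emph{refine} a set $A$, split it in the proportions $2^{-1},\dots,2^{-r},2^{-r}$, independently of the sets
already present. Add each of the first $r$ parts to the list $N$ times as an ordinary set, and add the last part as
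a thin set. This adds to $P^\pi$ the space $\mathcal R_B$ with $B=\{a:\vartheta_a\in A\}$.

Let $x$ be an independent sample on $\{1,\dots,n\}$, and put
\[
\D_n(\pi)=\E\D(P^\pi),\qquad\delta_n(\pi)=\E\delta(e_n|P^\pi),\qquad h_n(\pi)=\E\,h(Ox|\omega_{P^\pi}).
\]
In the last quantity we condition on $P^\pi$ but not on $x$. In the second one, $e_n$ may be replaced by any $e_a$.
The left-hand side of (\ref{main}) is $\D_n(\emptyset)$.

\begin{proposition}\label{p:main}
One can choose $N,J\le L^C$ and $\gamma\ge L^{-C}$, independently of $K$, so that the following holds. For every
pattern with $|\pi|\le K-J$ there are patterns $\pi',\pi'',\pi_1,\dots,\pi_{|\pi|}$, each with at most $|\pi|+J$ sets
and the same for all sizes of the matrix, such that
\begin{align}
\D_n(\pi)+\delta_n(\pi)&\le\D_{n-1}(\pi)+h_{n-1}(\pi)+CL,\label{bal}\\
h_n(\pi)&\le(1-2\gamma)\delta_n(\pi')+\gamma\,\delta_n(\pi'')+\Er,\label{gain}\\
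\D_n(\pi)&\le\D_n(\emptyset)+C\Theta\sum_j\delta_n(\pi_j)+\Er.\label{pin}
\end{align}
\end{proposition}

\textit{Proof of (\ref{bal}).} We have $P^\pi+e_n=P\oplus\R e_n$, where $P\subset\R^{n-1}$ is the space of the same
pattern for the size $n-1$. Let $W'$ be the upper left minor of $W$, let $x$ be the last column without $w_{nn}$, and
let $U$ be Haar distributed among the orthogonal maps of $\R^{n-1}$ fixing $P$. Then $\D(P\oplus\R e_n)$ is the
relative entropy of $(w_{nn},UW'U^T,Ux)$. By the chain rule it is a sum of three terms. The first is at most $CL$, and
the second is $\D(P)$ for the size $n-1$. The third is the conditional relative entropy of $Ox$ given $\omega_P$. It
exceeds $h(Ox|\omega_P)$ by at most $Cn\tau_0/t\le1$, because $x$ has a Gaussian component of variance $t$.

\medskip

\textit{Proof of (\ref{gain}).} Fix $P=P^\pi$ with $\dim P\le\Er$. Let $B$ be a uniform random set of indices. Let
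$x_1^i$ and $x_2^i$, $1\le i\le N$, be independent samples on $B$ and on $B^c$ respectively, and let
$x=x_1^1+x_2^1$. Put $X_j^i=\sqrt2\,Ox_j^i$. Let $\omega^*$ consist of $\omega_P$ and of all the $X_j^i$ except
$X_1^1$, and set
\[
d(\tau)=d_\tau(Ox|\omega_P),\quad d^*(\tau)=d_\tau(X_1^1|\omega^*),\quad
h=\int d(\tau)\mu(d\tau),\quad h^*=\int d^*(\tau)\mu(d\tau).
\]
With $\beta=N^2/(N-1)^2$ and $\Delta=\E_x\Delta(P+x)$, the index $a$ being uniform on $\{1,\dots,n\}$, we claim that
\begin{equation}\label{three}
d(\tau)\le\beta d^*(\tau),\qquad d(\tau)\le d^*(2\tau),\qquad
d(\tau)\le\ell^C\Delta/\tau\quad(4\ell^2\le\tau\le n).
\end{equation}
The first two bounds hold for all $\tau>0$.

For the first bound take independent Gaussian vectors $g_j^i$ and put $g=(g_1^1+g_2^1)/\sqrt2$. Let $U_j^i$ be the
conditional mean of $V_j^i=\sqrt\tau X_j^i-g_j^i$ given $\omega_P$ and all the vectors $X_j^i+\sqrt\tau g_j^i$. By
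symmetry $\E|U_j^i|^2\le d^*(\tau)$. For $i\ge2$ the vector $V_2^i$ has mean zero given
$(\omega_P,Ox+\sqrt\tau g)$. So we may replace $V_2^1$ by $V_2^1-\frac1{N-1}\sum_{i\ge2}V_2^i$ in (\ref{d}), and
\[
d(\tau)\le\frac12\E\Big|U_1^1+\frac N{N-1}\Big(U_2^1-\frac1N\sum_iU_2^i\Big)\Big|^2\le\beta d^*(\tau).
\]
Here the two summands are orthogonal, since the $U_2^i$ are exchangeable jointly with $U_1^1$.

For the second bound note that $Ox+\sqrt\tau g=\big((X_1^1+\sqrt{2\tau}g)+X_2^1\big)/\sqrt2$. The vectors
$\sqrt{2\tau}X_1^1-g$ and $\sqrt\tau Ox-g$ differ by $\sqrt{\tau/2}\,(X_1^1-X_2^1)$. This difference has mean zero
given $(W,O,x,g)$, by the symmetry between $B$ and $B^c$. Jensen's inequality gives the bound.

For the third bound let $f$ be the logarithm of the conditional density of $Ox+\sqrt\tau g$, given $\omega_P$, with
respect to $N(0,(1+\tau)I)$. Take $F$ and $\sigma$ as in Lemma \ref{l:herm} and put $z=Ox$. Integration by parts and
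the Poincar\'e inequality give
\[
(1+\tau)I_\tau=\E\{\langle z,\nabla F(z)\rangle-\Tr\nabla^2F(z)\},\qquad\E\sigma^2(z)\le\tau I_\tau .
\]
Apply (\ref{stein}) to each $x_a$. With $y=Oe_a$ and $a$ uniform we obtain, up to a negligible error,
\[
\tau I_\tau\le Cn\big|\E\nabla^3F(z)[y^{\otimes3}]\big|
+C\ell^4n\,\E\sup_{|u|\le2\ell}\big|\nabla^4F(z+uy)[y^{\otimes4}]\big|.
\]
Condition on $x$ and $\omega_{P+x}$, which determine $F$ and $z$. By Lemmas \ref{l:mom} and \ref{l:herm} the
right-hand side is at most $\ell^C\tau^{-3/2}(\tau I_\tau\Delta)^{1/2}$. So $I_\tau\le\ell^C\Delta\tau^{-4}$, and
(\ref{three}) is proved.

The function $e=\beta d^*-d$ is nonnegative, and $d(\tau)\le d(2\tau)+e(2\tau)$. Let $T=2^{j_0}\tau_0\in[4\ell^2,n/2]$.
Iterating this inequality, we get for $0\le j\le j_0$
\[
\int_{2^j\tau_0}^{2^{j+1}\tau_0}d(\tau)\frac{d\tau}\tau\le\frac{\ell^C\Delta}T+\int_{\tau_0}^{2T}e(\tau)\frac{d\tau}\tau
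\le\frac{\ell^C\Delta}T+CT^2(\beta h^*-h).
\]
We have $j_0\le CL$. The part of $h$ coming from $\tau\ge T$ is the relative entropy at $\tau=T$, which is at most
$d(T)$ by the logarithmic Sobolev inequality. Choosing $T\le L^C$ large enough, we conclude that
$h\le CLT^2(\beta h^*-h)+\Delta/4$. With $4\gamma=(1+CLT^2)^{-1}$ this reads
\begin{equation}\label{hh}
h\le(1-4\gamma)\beta h^*+\gamma\Delta .
\end{equation}
The mean of $\Delta$ over $P$ is at most $\delta_n(\pi'')+\Er$, where $\pi''$ is $\pi$ with the ordinary set $[0,1]$
added.

It remains to bound $h^*$. Revealing $B$ and all the $x_j^i$ can only increase it. Let $v=x_1^1$, and let $P^*$ be
spanned by $P$ and the other $x_j^i$. Outside a negligible event $2|v|^2=n+O(\ell^C\sqrt n)$ and
$|\Pi_{P^*}v|^2\le\Er$. We apply the two parts of Lemma \ref{l:hd} and then Lemma \ref{l:q}, with the forms $q$ built
on $P^*$:
\[
h^*\le\E\delta(v|P^*)+\Er\le\Big(1+\frac1N\Big)\frac2n\E q_{\R v}(v)+\Er
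\le\Big(1+\frac CN\Big)\frac2n\E\sum_{a\in B}\delta(e_a|P')+\Er .
\]
Here we take for $P'$ the span of $P^*$, $\mathcal R_B$, $\mathcal R_{B^c}$ and one more independent sample on $B$,
and we have used $\sum_a|\Pi_{P'}e_a|^2=\dim P'$.

After averaging over $P$, the space $P'$ has the law of $P^{\pi'}$. To form $\pi'$, split $[0,1]$ into two halves
independent of the sets of $\pi$, add each half $N$ times, and refine both halves. The pairs $(B,P')$ and $(B^c,P')$
have the same law, so the mean of $\frac2n\sum_{a\in B}\delta(e_a|P')$ equals $\delta_n(\pi')$. Now (\ref{gain})
follows from (\ref{hh}) with $N=\lceil C/\gamma\rceil$ and $J=2N+2(Nr+1)$.

\medskip

\textit{Proof of (\ref{pin}).} Let $A_0$ be the union of the thin sets. As long as some ordinary set $A_j$ has
$|A_j\setminus A_0|\le\Theta/n$, replace it by the thin set $A_j\setminus A_0$ and update $A_0$. Then remove $A_0$
from the remaining ordinary sets. These operations only enlarge $P^\pi$. So we may assume that the ordinary sets
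$A_j$ avoid $A_0$ and have measure greater than $\Theta/n$.

Let $v_j$ be their samples. By Bernstein's inequality and the choice of $\Theta$, the Gram matrix of the vectors
$v_j/\sqrt{n|A_j|}$ is at least $I/2$ outside a negligible event. Lemma \ref{l:hd}(b) with $P=0$ and $Q=P^\pi$ gives
\[
\D_n(\pi)-\D_n(\emptyset)\le2+\E\sum_{a:\,\vartheta_a\in A_0}q_Q(e_a)+2\sum_j\frac{\E q_Q(v_j)}{n|A_j|}.
\]
The space $Q+e_a$ is independent of $\vartheta_a$. So the first sum has mean $n|A_0|\,\E q_{Q+e_n}(e_n)$, and we put
$\pi_j=\pi$ for the thin sets. For an ordinary set, let $\pi_j$ be $\pi$ with $A_j$ refined. Lemma \ref{l:q}(b) and
the same independence give
\[
\E q_Q(v_j)\le2n|A_j|\,\E q_{P^{\pi_j}+e_n}(e_n).
\]
By Lemma \ref{l:q}(a), $\E q_{P^{\pi_j}+e_n}(e_n)\le2\delta_n(\pi_j)+\Er$ in both cases. $\square$

\medskip

Our next aim is to bound $\D_n(\emptyset)$ in terms of the quantities $\delta$ and $h$. We need a weak form of the
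local semicircle law (see \cite{EY}). We recall its proof, since our diagonal variances are arbitrary.

\begin{lemma}\label{l:loc}
Let $W$ have independent entries satisfying (\ref{cond}), not necessarily identically distributed, and let
$R(\zeta)=(W-\zeta)^{-1}$. There is $\eta=\ell^Cn^{-1/2}$ such that, outside a negligible event,
$\|W\|_{op}\le2.1\sqrt n$ and
\[
c\le\sqrt n\,|R_{aa}(u+i\eta)|\le C\qquad(1\le a\le n,\ |u|\le2.2\sqrt n).
\]
In particular, every interval of length $\eta$ contains at most $\ell^C$ eigenvalues, and all entries of the unit
eigenvectors are at most $\ell^Cn^{-1/2}$.
\end{lemma}

\textit{Proof.} The bound for the norm follows from \cite{Vu} by truncation and concentration. Let $z=\zeta/\sqrt n$
and $w=z+n^{-1/2}\Tr R(\zeta)$. The Schur complement formula and the concentration of quadratic forms give
\[
-(\sqrt nR_{aa})^{-1}=w+o(1+|w|^{1/2}),
\]
uniformly for $|\Re z|\le2.2$ and $\ell^C/n\le\Im z\le1$. If $|w|=1/2$, then $z=w+w^{-1}+o(1)$. Since $\Im z>0$ and
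$\Im w>0$, this forces $|\Re z|=5/2+o(1)$, which is impossible. As $|w|\ge1$ for $\Im z=1$, we have $|w|>1/2$
throughout. Hence $\sqrt n|R_{aa}|\le3$. Then $|w|\le C$, and the lower bound follows. The last two claims follow by
taking imaginary parts. $\square$

\medskip

We call a spectrum \emph{regular} if it satisfies the above bound on the number of eigenvalues. We call a vector
\emph{flat} if its coordinates in the eigenbasis satisfy the above bound on the entries. Let
$\Lambda=\mathrm{diag}(\lambda)$. For a symmetric matrix $B$, written in the eigenbasis, put
\[
B^\sharp_{ij}=B_{ij}\mathbf{1}_{|\lambda_i-\lambda_j|\le\eta},\qquad\Omega(B)_{ij}=c_{ij}B_{ij},\qquad
c_{ij}=\frac{\mathbf{1}_{|\lambda_i-\lambda_j|>\eta}}{\lambda_j-\lambda_i}.
\]
The matrix $\Omega(B)$ is antisymmetric, and for a regular spectrum
\begin{equation}\label{split}
B=B^\sharp+[\Omega(B),\Lambda],\qquad\kappa:=\max_i\sum_j|c_{ij}|\lesssim\sqrt n .
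\end{equation}
Let $H_n(s)$ be the relative entropy of the spectrum of $e^{-s}W+\sqrt{1-e^{-2s}}\,G$, with a new independent $G$.
Thus $H_n(0)=\D_n(\emptyset)$.

\begin{lemma}\label{l:short}
If $s_0\lesssim1/n$, then $H_{n-1}(0)-H_{n-1}(s_0)\lesssim1+\delta_n(\emptyset)+h_{n-1}(\emptyset)$.
\end{lemma}

\textit{Proof.} Let $e=e_n$. Let the entries of $W$ follow independent Ornstein--Uhlenbeck processes which preserve
the GOE. We give them the rate $1$ in the minor $W'$, the rate $1+n$ in the last column $x$, and the rate $1+2n$ in
the corner. The Dirichlet form is the Gaussian mean of $\|\nabla f\|^2+n|(\nabla f)e|^2$, and the flow commutes with
the conjugations fixing $e$.

At time $s$ let $p_1=p_{\R e}$ and $p_0=p_{\{0\}}$, and let $p'$ be the analogue of $p_0$ for the minor. Denote by
$\D_1,\D_0,\D'$ the corresponding relative entropies, so that $\D'=H_{n-1}(s)$. Put
\[
S_1=\nabla\log p_1(W),\qquad S_0=\nabla\log p_0(W),\qquad S'=\nabla\log p'(W'),
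\]
the last matrix being extended by zeros. By invariance, $S_0$ commutes with $W$ and $S'$ commutes with $W'$. Each of
the three laws has a Gaussian component of variance $c(t+s)$, so the fourth moments of the scores are at most
$n^C(t+s)^{-2}$. Since $\int_0^1ds/(t+s)\le CL$, negligible events may be discarded in all the integrals below.
These integrals are taken over $0\le s\le s_0$, and they are finite.

Averaging over $O(n)$ gives $\E\langle S_1,S_0\rangle=\E\|S_0\|^2$. Integrating over the last column gives
$\E\langle S_1,S'\rangle=\E\|S'\|^2$. Therefore
\begin{align*}
-\frac d{ds}\D'&=\E\|S'\|^2,\\
-\frac d{ds}(\D_1-\D')&=\E\|S_1-S'\|^2+n\E|S_1e|^2,\\
-\frac d{ds}(\D_1-\D_0)&=\E\|S_1-S_0\|^2+n\E|S_1e|^2-n\E\langle S_1e,S_0e\rangle .
\end{align*}
Both differences are nonnegative. By (\ref{bal}), at $s=0$ they are at most
$\Delta=CL+\delta_n(\emptyset)+h_{n-1}(\emptyset)$. Put
\[
\mathcal Q=n\int\E|S_0e|^2,\qquad\mathcal I=\int\E\big(\|S_0\|^2+\|S'\|^2\big),\qquad
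\mathcal Y=\Delta+\sqrt{\Delta\mathcal Q}.
\]
Integrating, we obtain
\begin{equation}\label{diss}
\int\E\big(\|S_1-S'\|^2+n|S_1e|^2\big)\le\Delta,\qquad\int\E\|S_1-S_0\|^2\le\mathcal Y,\qquad
\D_1-\D_0\le\mathcal Y .
\end{equation}
We will prove that
\begin{equation}\label{IQ}
\mathcal I\lesssim\mathcal Q+\mathcal Y,\qquad\mathcal Q\lesssim\mathcal Y+\sqrt{\mathcal I\mathcal Y}.
\end{equation}
If $\mathcal Q\ge\Delta$, these bounds give $\mathcal Q\lesssim\mathcal Q^{3/4}\Delta^{1/4}$. So in all cases
$\mathcal Q\lesssim\Delta$ and $\mathcal I\lesssim\Delta$, which implies the lemma.

Let $y$ be the vector $e$ written in the eigenbasis of $W$. For the first bound in (\ref{IQ}) consider the seminorm
\[
|A|_*^2=\frac{n\eta}\pi\int_\R|AR(u+i\eta)e|^2du=\Tr ATA .
\]
In the eigenbasis $|T_{ij}|=2n\eta|y_iy_j|/|\lambda_i-\lambda_j+2i\eta|$. By Lemma \ref{l:loc} the row sums of these
moduli are $\lesssim1$, so $|A|_*\lesssim\|A\|$. Since $S_0$ commutes with $W$, we have $|S_0|_*^2=n|S_0e|^2$. The
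first $n-1$ coordinates of $R(\zeta)e$ are $-R_{nn}(\zeta)(W'-\zeta)^{-1}x$. Hence the lower bound of Lemma
\ref{l:loc} gives $|S'|_*^2\ge c|S'x|^2$. Thus
\[
|S'x|^2\lesssim n|S_0e|^2+\|S_0-S'\|^2 .
\]
As $x$ is independent of $W'$, we have $\E|S'x|^2=2\E\|S'\|^2$. Together with (\ref{diss}) this proves the first bound.

For the second bound let $\theta=\theta(\lambda)$ be the eigenvalues of $S_0$, and let $V=ee^TS_0+S_0ee^T$. In the
eigenbasis $V_{ij}=(\theta_i+\theta_j)y_iy_j$, and
\[
|S_0e|^2=\langle S_0e,S_1e\rangle-\langle V,S_1-S_0\rangle .
\]
The first term contributes at most $\mathcal Y$ to $\mathcal Q$. Split $V$ according to (\ref{split}). We have
$n\|V^\sharp\|\lesssim\|S_0\|$, so $V^\sharp$ contributes $\lesssim\sqrt{\mathcal I\mathcal Y}$.

Next, $S_1-S_0=\nabla\log(p_1/p_0)$, and $p_1/p_0$ is the conditional density of $y$ on the sphere given $\lambda$.
The commutator in (\ref{split}) leaves $\lambda$ fixed and moves $y$ along the field $-\Omega(V)y$. Integration by
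parts on the sphere gives
\[
\E\{\langle[\Omega(V),\Lambda],S_1-S_0\rangle|\lambda\}=\sum_{i<j}c_{ij}(\theta_i+\theta_j)(m_j-m_i),
\qquad m_i=\E\{y_i^2|\lambda\}-\frac1n .
\]
The modulus of this sum is at most $C\kappa|\theta||m|$. Outside a negligible set of $\lambda$ we have
$\E\{y_i^2|\lambda\}\lesssim1/n$ for all $i$. On this set a coupling of $y$ with a uniform $\bar y$ gives
$|m|^2\lesssim n^{-1}\E\{|y-\bar y|^2|\lambda\}$. By Talagrand's inequality and (\ref{diss}), the mean of the
right-hand side is $\lesssim\mathcal Y/n^2$. So the commutator contributes
$\lesssim\sqrt{ns_0\,\mathcal I\mathcal Y}$ to $\mathcal Q$. This proves (\ref{IQ}). $\square$

\medskip

For longer times we use the fact that a change of one entry is, up to a conjugation, a very small change of the
matrix. For a complex symmetric $B$ and $p\in\{2,\infty\}$, let $|B|_p$ be the least value of $n^{-1/p}\|b\|_{\ell^p}$
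over the nonnegative vectors $b$ with $|B_{ij}|\le b_i+b_j$ for all $i,j$.

\begin{lemma}\label{l:nf}
Let $\lambda$ be regular. On a ball $|E|_\infty\le L^{-C}n^{-1/2}$ there is an analytic map $\Phi$, with $\Phi(0)=0$
and linear part $E\mapsto E^\sharp$, such that
\[
\|\Phi(E)-\Phi(E')\|\lesssim\sqrt n\,|E-E'|_2 .
\]
For real $E$ the matrices $\Lambda+E$ and $\Lambda+\Phi(E)$ are orthogonally conjugate.
\end{lemma}

\textit{Proof.} The matrix $(|c_{ij}|)$ has norm at most $\kappa$ on $\ell^2$ and on $\ell^\infty$. If $b,b'$ are
majorants of $B,B'$ as above, then $|(\Omega(B)B')_{ij}|\le\sum_l|c_{il}|(b_i+b_l)(b'_l+b'_j)$. Hence
\[
|[\Omega(B),B']|_p\le C\kappa\min\big(|B|_p|B'|_\infty,\,|B|_\infty|B'|_p\big).
\]
By (\ref{split}), $e^{\Omega(B)}(\Lambda+B^\sharp)e^{-\Omega(B)}=\Lambda+B+\Xi(B)$, where
\[
\Xi(B)=\sum_{j\ge1}\mathrm{ad}_{\Omega(B)}^{\,j}\Big(\frac{B^\sharp}{j!}+\frac{B-B^\sharp}{(j+1)!}\Big).
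\]
Thus $\Xi$ has Lipschitz constant at most $1/2$ in both norms on the ball $|B|_\infty\le c/\kappa$. The contraction
principle solves $B+\Xi(B)=E$ analytically in $E$, with Lipschitz constant $2$ in both norms. Take $\Phi(E)=B^\sharp$
and use $\|B^\sharp\|\lesssim\sqrt n|B|_2$. $\square$

\begin{lemma}\label{l:long}
There is $s_0\lesssim1/n$ such that $H_n(s_0)\lesssim1+\delta(e_1|\R e_2)$.
\end{lemma}

\textit{Proof.} Let $s_0\le s\le1$, $\tau=e^{2s}-1$, $I=-H_n'(s)$ and $\Delta=1+\delta(e_1|\R e_2)$. It suffices to
prove that $I\lesssim\Delta/\tau$, since $H_n(1)\le-H_n'(1)$ by the logarithmic Sobolev inequality.

Let $p_0$ be the invariant density at time $s$. Put $f(A)=\log p_0(e^{-s}A)$, and take $F$ and $\sigma$ as in Lemma
\ref{l:herm}. They are invariant under conjugations, and $\E\sigma^2(W)\le\tau I$. The Ornstein--Uhlenbeck generator
commutes with its semigroup, so
\begin{equation}\label{I=}
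I=\sum_{a<b}\E(w_{ab}\partial_{ab}-\partial_{ab}^2)F(W)+\sum_a\E(w_{aa}\partial_{aa}-2\partial_{aa}^2)F(W).
\end{equation}
We apply (\ref{stein}) to the first sum. By symmetry it is enough to consider $(a,b)=(1,2)$.

Condition on $\omega=\omega_{\R e_2}$, and write $y=Oe_1$ and $y'=Oe_2$ in the eigenbasis of $X$. The pair
$(\omega,y)$ has the same law as $(\omega,Oe_a)$ with $a\ne2$ uniform, so Lemma \ref{l:mom} applies to it. We may
assume that the spectrum is regular and that $y,y',\bar y$ are flat. Adding $u$ to $w_{12}$ turns $F(W)$ into
\[
\psi(u)=F(\Lambda+\Gamma_y(u)),\qquad\Gamma_y(u)=\Phi(uE_y),\qquad E_y=yy'^T+y'y^T .
\]
We have $|E_y|_\infty\lesssim1/n$, and $|E_v|_2\lesssim|v|/n$ for every vector $v$. So $\Gamma_y$ is analytic in a disc
of radius $L^{-C}\sqrt n$. Cauchy's estimates give, for $|u|\le2\ell$ and $1\le j\le4$,
\begin{equation}\label{cauchy}
\|\Gamma_y^{(j)}(u)\|\lesssim n^{-j/2},\qquad
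\|\Gamma_y^{(j)}(0)-\Gamma_{\bar y}^{(j)}(0)\|\lesssim n^{-j/2}|y-\bar y|.
\end{equation}
Moreover $\Gamma_y'(0)=E_y^\sharp=Ay$, where the linear map $A$ depends only on $\omega$ and has operator norm
$\lesssim n^{-1/2}$. We fix $s_0=L^C/n$ so large that $\|\Gamma_y(u)\|\le\sqrt\tau$ for $|u|\le2\ell$.

Let $\varrho=1+n\|\E\{y^{\otimes4}|\omega\}\|$, so that $\E\varrho^2\le C\Delta$. Let $u=u(y)$ maximize
$|\psi^{(4)}|$ on $[-2\ell,2\ell]$, and let $(\tilde y,\tilde u)$ be a conditionally independent copy. By
(\ref{cauchy}), the product $\langle\Gamma'_y(u),\Gamma'_{\tilde y}(\tilde u)\rangle$ differs from
$\langle Ay,A\tilde y\rangle$ by $\lesssim n^{-3/2}$. Its conditional fourth moment is therefore
\[
\lesssim\|A^{\otimes4}\E\{y^{\otimes4}|\omega\}\|^2+n^{-6}\lesssim\varrho^2n^{-6}.
\]
Apply Lemma \ref{l:herm} to each term of the chain rule for $\psi^{(4)}$. Listing the terms with
$\nabla F,\dots,\nabla^4F$ in this order, and using $n^{-1}\le\tau\le C$, we get
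\[
\E\Big\{\sup_{|u|\le2\ell}|\psi^{(4)}(u)|\,\Big|\,\omega\Big\}\lesssim\sigma\Big(\frac1{n^2\tau^{1/2}}+\frac1{n^2\tau}
+\frac\varrho{n^{5/2}\tau^{3/2}}+\frac\varrho{n^3\tau^2}\Big)\lesssim\frac{\sigma\varrho}{n^2\tau}.
\]

For the third derivative write $\psi'''(0)=\nabla^3F[(Ay)^{\otimes3}]+\Psi(y)$, where
\[
\Psi(y)=3\nabla^2F[\Gamma_y'(0),\Gamma_y''(0)]+\nabla F[\Gamma_y'''(0)].
\]
The conditional mean of the first term has modulus
$\lesssim\sigma(n\tau)^{-3/2}\|\E\{y^{\otimes3}|\omega\}\|$. The function $\Psi$, set equal to zero on vectors which
are not flat, is odd. So $\Psi(\bar y)$ has conditional mean zero. By (\ref{cauchy}),
$|\Psi(y)-\Psi(\bar y)|\lesssim\sigma\tau^{-1}n^{-3/2}|y-\bar y|$. Lemma \ref{l:mom} now gives
\[
|\E\psi'''(0)|\lesssim n^{-2}\tau^{-1}(\Delta\,\E\sigma^2)^{1/2}
\]
up to a negligible error.

For a diagonal entry we use only $\E w_{aa}=0$. This bounds its term in (\ref{I=}) by
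$C\ell^2\E\sup_{|u|\le2\ell}|\psi''(u)|$, where now $E_y=yy^T$. By the first bound of (\ref{cauchy}), which still
holds, $|\psi''|\lesssim\sigma/(n\tau)$.

Adding up, we find $I\lesssim1+\tau^{-1}(\Delta\tau I)^{1/2}$. Hence $I\lesssim\Delta/\tau$. $\square$

\medskip

\textit{Proof of Theorem \ref{t:1}.} Let $\pi_0$ consist of one thin set of measure $1/n$. For the size $m$, with
probability at least $c$, the space $P^{\pi_0}$ is spanned by a single coordinate vector other than $e_m$. So
$\delta(e_1|\R e_2)\le C\delta_m(\pi_0)$, and Lemmas \ref{l:short} and \ref{l:long} give
\begin{equation}\label{D0}
\D_m(\emptyset)\lesssim1+\delta_{m+1}(\emptyset)+h_m(\emptyset)+\delta_m(\pi_0).
\end{equation}
Take $K=k+J+J\lceil20\gamma^{-1}\log n\rceil$. For a number $\Upsilon$ with $k+2\le\Upsilon\le\Er$, put
\[
\chi_m=(1-\Upsilon^{-1})^{n+1-m},\qquad\mathcal M_j=\sup_{|\pi|\le j}\ \sum_{n/2\le m\le n+1}\chi_m\delta_m(\pi).
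\]
Let $|\pi|\le j\le K-J$. Multiply (\ref{bal}) for the size $m$ by $\chi_m$ and sum by parts. We have
$0\le\chi_{m+1}-\chi_m\le2\chi_m/\Upsilon$, and the terms at the lower end of the sum are negligible. Hence
\[
\sum_{m\le n+1}\chi_m\delta_m(\pi)\le\Big(1+\frac2\Upsilon\Big)\sum_{m\le n}\chi_mh_m(\pi)
+\frac2\Upsilon\sum_{m\le n}\chi_m\D_m(\pi)+\Er .
\]
By (\ref{gain}), the first sum on the right is at most $(1-\gamma)\mathcal M_{j+J}+\Er$. By (\ref{pin}), (\ref{D0}) and
(\ref{gain}), the second is at most $L^CK\Theta\mathcal M_{j+J}+\Er$. Choosing $\Upsilon=L^CK\Theta/\gamma$ with $C$
large, we obtain
\[
\mathcal M_j\le(1-\gamma/2)\mathcal M_{j+J}+\Er .
\]
Since $\mathcal M_K\le n^4$, iteration gives $\mathcal M_{k+J}\le\Er$.

For $m\ge n-k$ we have $\chi_m\ge c$. So (\ref{gain}) and (\ref{D0}) give $h_m(\pi)\le\Er$ and
$\D_m(\emptyset)\le\Er$ for $n-k\le m\le n$ and $|\pi|\le k$. For $k=0$ this is (\ref{main}). For general $k$, let
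$\pi^{(j)}$ consist of $j$ ordinary copies of $[0,1]$. Apply the chain rule, as in the proof of (\ref{bal}), to the
$k\times k$ corner, the minor of size $n-k$ and the last $k$ columns. Revealing the earlier columns only increases
each conditional relative entropy, so
\[
\D(\mathrm{span}\{e_{n-k+1},\dots,e_n\})\le Ck^2L+\D_{n-k}(\emptyset)+\sum_{j<k}h_{n-k}(\pi^{(j)})\le\Er.\quad\square
\]

\medskip

From now on $W$ again denotes the original matrix (\ref{MW}).

\medskip

\textit{Proof of Theorem \ref{t:2}.} Take $t=(n+\mathrm{Lip}\,F)^{-4}$. By Weyl's inequality, replacing $W$ by $W_t$
changes $\E F$ by at most $C\sqrt{tn}\,\mathrm{Lip}\,F\le C$. Now apply (\ref{main}) and the variational inequality
$\E F\le\log\E_Ge^F+D$. $\square$

\medskip

\textit{Proof of Theorem \ref{t:3}.} We use the following results on laws of random $n$-element subsets of a finite
set. Determinantal laws are strongly log-concave, and this property is preserved when all the weights are raised to
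a power in $[0,1]$ \cite[Theorem 1.7]{ALOV}. For a strongly log-concave law, and a function $F$ which changes by at
most $1$ when one point is moved,
\begin{equation}\label{conc}
\mathbf P\{|F-\E F|\ge u\}\le2e^{-u^2/2n}
\end{equation}
by \cite[Corollary 2]{CGM}. Also, the relative entropy with respect to such a law contracts by the factor $m/n$ when
one passes to a uniform $m$-element subset \cite[Section 4]{CGM}.

Restrict the GOE weight $\prod_{i<j}|\lambda_i-\lambda_j|\prod_ie^{-n\lambda_i^2/4}$ to a finite grid. Its square is
determinantal, so these results apply. Letting the grid fill the line, we obtain (\ref{conc}) for the GOE and for
bounded continuous symmetric $F$.

(a) By (\ref{conc}), the function $F=(\mathcal N_n[\varphi]-\E_G\mathcal N_n[\varphi])^2/(Cn)$ satisfies
$\E_Ge^F\le C$ for real $\varphi$. Apply Theorem \ref{t:2} to it.

(b) Consider the metric $\min_\varsigma\sum_j\min(1,|\lambda_j-\lambda'_{\varsigma(j)}|/\varepsilon)$ on spectra, where
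$\varsigma$ runs over the permutations. If $F$ is $1$-Lipschitz for it, then $\mathrm{Lip}\,F\le n/\varepsilon$ and
(\ref{conc}) holds. Theorem \ref{t:2}, applied to $n^{-1/2}(F-\E_GF)$, gives
$\E F-\E_GF\le C\sqrt n\log^C(n/\varepsilon)$. The Kantorovich duality yields the coupling.

(c) Let $f$, with values in $[0,1]$, be $1$-Lipschitz for the metric $\min(1,\|\cdot\|_\infty/\varepsilon)$ on
increasing $m$-tuples. Let $F$ be its average over the $m$-element subsets of the spectrum. On a grid, the
contraction of the entropy and Pinsker's inequality show that a law of relative entropy $D$ changes the mean of $F$
by at most $\sqrt{mD/2n}$. By the variational formula, $\log\E_Ge^{s(F-\E_GF)}\le s^2m/8n$, and this passes to the
limit. Apply Theorem \ref{t:2} to $s(F-\E_GF)$ with $s=\sqrt{n/m}$, and use the Kantorovich duality again. $\square$

\medskip

\textit{Proof of Proposition \ref{p:low}.} Let $m=\lfloor c\log(1/t)/\log n\rfloor$ with $c$ small. Let $\mathcal A$ be
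the event that the spectrum lies in $[-n,n]$ and that its first $m$ power sums are within $t^{1/4}$ of integers.
Since $\Tr W^j$ is an integer and $n^{Cm}\sqrt t\le t^{1/4}$, this event has probability at least $1/2$ for $W_t$.

For $G$, list the eigenvalues in random order and condition on all but $m$ of them. The remaining ones have density
proportional to $\prod_{i<j\le m}|\lambda_i-\lambda_j|\prod_{i\le m}\psi(\lambda_i)$, where $\psi(\lambda)$ is
$e^{-\lambda^2/4}$ times the modulus of a polynomial of degree at most $n$. Normalize $\psi$ so that its maximum on
$[-n,n]$ is $1$. The Vandermonde factor is $1/m!$ times the modulus of the Jacobian of the power sums. So the integral of this weight
over $\mathcal A$ is at most $(n^{Cm}t^{1/4})^m$.

Apply Markov's inequality for polynomials on an interval of length $1/n$ containing the maximum point of $\psi$. It
shows that $\psi\ge c$ on an interval of length $cn^{-3}$. So the total integral is at least $n^{-Cm^2}$. Hence
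$\mathcal A$ has probability at most $t^{m/8}$ for $G$, and the relative entropy is at least
$\frac m{16}\log(1/t)-\log2$. $\square$

\begin{thebibliography}{99}

\bibitem{ALOV} N. Anari, K. Liu, S. Oveis Gharan, C. Vinzant. Log-concave polynomials II: high-dimensional walks and
an FPRAS for counting bases of a matroid. arXiv:1811.01816.

\bibitem{BGL} D. Bakry, I. Gentil, M. Ledoux. \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.

\bibitem{Bl} N. Blachman. The convolution inequality for entropy powers. \emph{IEEE Trans. Inform. Theory}
\textbf{11} (1965), 267--271.

\bibitem{Bo} P. Bourgade. Extreme gaps between eigenvalues of Wigner matrices. arXiv:1812.10376.

\bibitem{BG} S. Bubeck, S. Ganguly. Entropic CLT and phase transition in high-dimensional Wishart matrices.
arXiv:1509.03258.

\bibitem{CES} G. Cipolloni, L. Erd\H{o}s, D. Schr\"oder. On the spectral form factor for random matrices.
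arXiv:2109.06712.

\bibitem{CGM} M. Cryan, H. Guo, G. Mousa. Modified log-Sobolev inequalities for strongly log-concave distributions.
arXiv:1903.06081.

\bibitem{ERSY} L. Erd\H{o}s, J. Ram\'{\i}rez, B. Schlein, H.-T. Yau. Universality of sine-kernel for Wigner matrices
with a small Gaussian perturbation. arXiv:0905.2089.

\bibitem{ESY} L. Erd\H{o}s, B. Schlein, H.-T. Yau. Universality of random matrices and local relaxation flow.
arXiv:0907.5605.

\bibitem{EY} L. Erd\H{o}s, H.-T. Yau. \emph{A Dynamical Approach to Random Matrix Theory}. AMS, 2017.

\bibitem{LS} B. Landon, P. Sosoe. Almost-optimal bulk regularity conditions in the CLT for Wigner matrices.
arXiv:2204.03419.

\bibitem{LP} A. Lytova, L. Pastur. Central limit theorem for linear eigenvalue statistics of random matrices with
independent entries. \emph{Ann. Probab.} \textbf{37} (2009), 1778--1840.

\bibitem{Mo} A. Montanari. Estimating random variables from random sparse observations. \emph{Eur. Trans.
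Telecommun.} \textbf{19} (2008), 385--403.

\bibitem{Sh} M. Shcherbina. Central limit theorem for linear eigenvalue statistics of the Wigner and sample
covariance random matrices. arXiv:1101.3249.

\bibitem{SW} P. Sosoe, P. Wong. Regularity conditions in the CLT for linear eigenvalue statistics of Wigner matrices.
\emph{Adv. Math.} \textbf{249} (2013), 37--87.

\bibitem{St} A. Stam. Some inequalities satisfied by the quantities of information of Fisher and Shannon.
\emph{Inform. Control} \textbf{2} (1959), 101--112.

\bibitem{TV} T. Tao, V. Vu. Random matrices: universality of local eigenvalue statistics. \emph{Acta Math.}
\textbf{206} (2011), 127--204.

\bibitem{Vu} V. Vu. Spectral norm of random matrices. \emph{Combinatorica} \textbf{27} (2007), 721--736.

\bibitem{Zh} A. Zhang. Quantitative gap universality for Wigner matrices. arXiv:2507.20442.

\end{thebibliography}

\end{document}
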